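\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,fullpage,enumitem}
\setlist[enumerate,1]{label=\textit{\roman*)}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\fa}{\mathfrak a}\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}\newcommand{\fl}{\mathfrak l}
\newcommand{\fq}{\mathfrak q}\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}\newcommand{\fz}{\mathfrak z}
\newcommand{\fsl}{\mathfrak{sl}}\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\fso}{\mathfrak{so}}\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\Spin}{\mathrm{Spin}}
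\newcommand{\git}{/\!\!/}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\codim}{codim}

\title{The dual group of a hyperspherical variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Relative Langlands duality predicts that an anomaly-free hyperspherical $G$-variety $M$ determines a reductive subgroup of the Langlands dual group $G^\vee$ together with a commuting $\SL(2)$. A general construction was known only for (twisted) cotangent bundles. We construct this pair without a polarization, for every reductive $G$, under a connectedness hypothesis which holds after a finite \'etale cover. We also show that $M$ can be recovered from its dual group and a finite set of hyperplanes.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected complex reductive group with Langlands dual $G^\vee$. A spherical $G$-variety $X$ has a dual group $G_X^\vee$, which comes with a homomorphism $G^\vee_X\times\SL(2)\to G^\vee$. Following work of Gaitsgory and Nadler \cite{GN}, this homomorphism was described by Sakellaridis and Venkatesh \cite{SV}. Its existence was proved by Knop and Schalke \cite{KS}.

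Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV} replace $T^*X$ by an arbitrary \emph{hyperspherical} Hamiltonian variety $M$. They expect every anomaly-free $M$ to have a dual \cite[\S5.3]{BZSV}. The dual is built from a subgroup $G_M^\vee\subseteq G^\vee$, a commuting $\SL(2)$, and a symplectic representation of $G_M^\vee$. Their construction requires $M$ to be polarized, i.e., a possibly twisted cotangent bundle. Beyond that case, duals have been proposed by going through tables, for instance for symplectic vector spaces by Mao, Wan and Zhang \cite{MWZ} and for simple $G$ by Tang, Wan and Zhang \cite{TWZ}.

It is clear what $G_M^\vee$ should look like. By work of Losev, the quotient $M\git G$ has the form $\fa^*/W$, where $\fa^*$ lies in a Cartan subalgebra of $\fg^\vee$ and $W$ is finite. These should be the Cartan subalgebra and the Weyl group of $G_M^\vee$. The $\SL(2)$ should be principal in the centralizer $L^\vee$ of $\fa^*$. The problem is whether such a subgroup exists. To state our answer, recall that $M$ is a vector bundle over a distinguished orbit $G/H$.

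\begin{theorem}\label{thm:A}
Let $M$ be an anomaly-free hyperspherical $G$-variety with $H$ connected. Then $G^\vee$ has a connected reductive subgroup $G_M^\vee$ with Cartan subalgebra $\fa^*$ and Weyl group $W$ which commutes with a principal $\SL(2)$ of $L^\vee$. Its coroots can be taken primitive in the root lattice of $G$, and then it is unique up to conjugation.
\end{theorem}

If $H$ is disconnected, the theorem applies to the finite \'etale cover of $M$ belonging to $H^\circ$. Neither this step nor the anomaly condition can be omitted (Remarks~\ref{rem}).

Our second result says that little is lost in passing to the dual group. A hyperplane of $\fa^*$ is called \emph{special} if, transversally to it, $M$ looks like $T^*\CC$ or $T^*(\SL(2)/\Gm)$; see Section~\ref{sec:recover}.

\begin{theorem}\label{thm:B}
A variety $M$ as in Theorem~\ref{thm:A} is determined, as a Hamiltonian $G$-variety, by the subgroup $G_M^\vee\subseteq G^\vee$ and the set of special hyperplanes.
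\end{theorem}

The special hyperplanes should be kernels of weights of the symplectic representation mentioned above. That representation is not constructed in this paper.

The strategy is taken from Knop's proof of functoriality \cite{Kn19}. There the dual group is generated by subgroups of rank one. Each of them is isolated by moving to a general point of a wall of the valuation cone, and is then studied with Akhiezer's classification \cite{Akh}. Without a polarization there is no variety $X$ to degenerate. Instead, we move to a general point of a wall in $\fa^*$ and take a symplectic slice. This yields one copy of $\fsl_2$ in $\fg^\vee$ for each simple reflection. The relations between these copies are proved by the same reduction in codimension two. The anomaly condition is needed in both steps.

\section{Model varieties and the dual group}

We work over $\CC$. Let $T\subseteq G$ be a maximal torus, with character group $\Lambda$ and Weyl group $W_G$. Then $\ft^*=\Lambda\otimes\CC$ is a Cartan subalgebra of $\fg^\vee$. We identify $\fg^*$ with $\fg$ by the trace form of a faithful representation.

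Let $H\subseteq G$ be reductive, let $(e,h,f)$ be a possibly zero $\fsl_2$-triple centralized by $H$, and let $V$ be a symplectic $H$-module with moment map $\mu_V$. The \emph{model variety} $M_G(H,e,V)$ is the Hamiltonian reduction of $G\times(e+\fg_f)\times V$ by $H$, where $\fg_f$ is the centralizer of $f$. Explicitly,
\begin{equation}\label{eq:model}
M=G\times^HN,\qquad N=(\fg_f\cap\fh^\perp)\oplus V,\qquad
\mu[g,u,v]=g\,(e+u+\mu_V(v)).
\end{equation}
There is a $\Gm$-action commuting with $G$ for which $\mu$ and the symplectic form $\omega$ have weight $2$. It grades $\CC[M]^G=\CC[N]^H$. Here $V$ has weight $1$, and the $(-k)$-eigenspace of $h$ in $\fg_f$ has weight $k+2$.

The variety $M$ is \emph{coisotropic} if its general orbits are. By the structure theorem \cite[Thm.~3.6.1]{BZSV}, a hyperspherical variety is a coisotropic model variety with connected generic stabilizer. It is \emph{anomaly-free} if $c_2(TM)\in H^4_G(M,\ZZ)$ is congruent modulo $2$ to the square of an integral class \cite[\S5.1]{BZSV}. Since $H^2(B\SL(2),\ZZ)=0$, this implies:
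\begin{equation}\tag{A}
\text{For every $\SL(2)\to H$, the Dynkin index of $\fg/\fh\oplus N$ is even.}
\end{equation}
The index is normalized so that $\CC^2$, $S^2\CC^2$, $S^3\CC^2$ have index $1$, $4$, $10$. The tangent space at any point $[1,n]$ is isomorphic to $\fg/\fh\oplus N$ as a module for any reductive subgroup of $H_n$. So (A) implies the same parity condition at all points of $M$.

\begin{definition}
A model variety is \emph{admissible} if it is coisotropic, $H$ is connected, and (A) holds.
\end{definition}

\begin{theorem}[{\cite[\S1.2]{Lo09}}]\label{thm:losev}
Let $M$ be a coisotropic model variety. There are a subspace $\fa^*\subseteq\ft^*$ and a subgroup $W$ of $N_{W_G}(\fa^*)/C_{W_G}(\fa^*)$ such that $M\git G\cong\fa^*/W$ over $\fg\git G=\ft^*/W_G$. The quotient map $\Psi:M\to\fa^*/W$ is equidimensional.
\end{theorem}

The pair $(\fa^*,W)$ is unique up to $W_G$. We fix it, along with the isomorphism, and put $\rk M:=\dim\fa^*$. Linear forms on $\fa^*$ have weight $2$. Let $L\subseteq G$ and $L^\vee\subseteq G^\vee$ be the centralizers of $\fa^*$. We fix a principal $\SL(2)\to L^\vee$ and denote its centralizer in $G^\vee$ by $Q$. The Lie algebra $\fq$ is reductive, and the center of $\fl^\vee$ is a Cartan subalgebra of it. Roots of $\fq$ refer to this Cartan subalgebra. None of them vanishes on $\fa^*$.

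Let $M$ be admissible. We will see in Lemma~\ref{lem:generic} that its generic stabilizer $L_0$ lies between $[L,L]$ and $L$. Let $\Xi\subseteq\Lambda$ be the character group of $L/L_0$. It is a lattice in $\fa^*$. We will also see that $W$ is generated by reflections (Proposition~\ref{prop:refl}). The fixed hyperplane of a reflection is called a \emph{mirror}.

Choose a chamber for $W$. As in \cite{SV,KS}, write each simple reflection as $\chi\mapsto\chi-\langle\chi,\sigma^\vee\rangle\sigma$, where $\sigma$ is primitive in the root lattice of $G$ and $\sigma^\vee$ is positive on the chamber. Let $\Sigma$ be the set of these $\sigma$ and put $\tilde\Xi:=\Xi+\ZZ\Sigma$. The precise form of Theorem~\ref{thm:A} is the following.

\begin{theorem}\label{thm:main}
Let $M$ be admissible.
\begin{enumerate}
\item There is a connected reductive group $G_M^\vee$ with cocharacter lattice $\tilde\Xi$, simple coroots $\sigma\in\Sigma$ and simple roots $\sigma^\vee$.
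\item The map of tori given by $\tilde\Xi\subseteq\Lambda$ extends to a homomorphism $\varphi:G_M^\vee\to Q$ with finite kernel.
\item The extension is unique up to conjugation by the center of $L^\vee$.
\item If $L_0$ is connected, then $\tilde\Xi=\Xi$ and $\varphi$ is injective.
\end{enumerate}
\end{theorem}

\begin{remarks}\label{rem}
\textit{i)} By Chevalley's theorem, $M\git G\cong\fg_M^\vee\git G_M^\vee$. For $M=T^*X$, uniqueness shows that $\varphi$ is the homomorphism of \cite{KS}.

\textit{ii)} Condition (A) is needed in rank one. For $\SL(2)\times\SO(3)$ acting on $\CC^2\otimes\CC^3$ we have $W=\{\pm1\}$. The space $\fa^*$ is spanned by $\frac12\alpha+\alpha'$, where $\alpha,\alpha'$ are the simple roots. This is not the Cartan subalgebra of any $\fsl_2\subseteq\fg^\vee$.

\textit{iii)} It is needed again in rank two. Take $G=\Sp(4)$, $H=\SL(2)\times\SL(2)$, $e=0$ and $V=\CC^4$. There are two basic invariants of weight $4$, and $W$ is generated by the reflections in the long roots. The corresponding roots of $G^\vee$ are short, so they do not belong to a proper subgroup of maximal rank.

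\textit{iv)} Connectedness of $H$ is needed as well. Take $G=\Sp(4)\times\Gm$, $H=\Sp(4)\times\{\pm1\}$, $e=0$ and $V=\CC^4\oplus(\CC^4\otimes\mathrm{sgn})$. Then $W$ has order $2$ while $\fq$ is abelian.
\end{remarks}

\section{Reduction to small rank}

From now on $M$ is admissible. For $\lambda\in\fa^*$ let $G_\lambda\subseteq G$ and $W_\lambda\subseteq W$ be the stabilizers. The fiber of $\Psi$ over $\lambda$ contains a unique closed orbit. Choose a point $y$ in it with Jordan decomposition $\mu(y)=\lambda+e_y$, and let $H_y$ be its stabilizer. We use the symplectic slice theorem in the following form.

\begin{theorem}[\cite{Lo06}; see also {\cite[\S5]{Kn06}}]\label{thm:slice}
There is a model variety $M_{G_\lambda}(H_y,e_y,V_y)=G_\lambda\times^{H_y}N_y$ with the following property. Shift its moment map by $\lambda$ and induce it to $G$. Then $Gy\subseteq M$ and the zero section of $G\times^{H_y}N_y$ have saturated analytic neighborhoods which are isomorphic as Hamiltonian $G$-manifolds.
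\end{theorem}

Let $\fz_\lambda$ be the intersection of $\fh_y^\perp$ with the center of $\fg_\lambda$, and put $G':=[G_\lambda,G_\lambda]H_y^\circ$. We call
\[
M_\lambda:=M_{G'}(H_y^\circ,e_y,V_y)
\]
the \emph{localization} of $M$ at $\lambda$. Up to finite covers, $G_\lambda\times^{H_y}N_y$ is the product of $M_\lambda$ and the cotangent bundle of a torus with Lie algebra $\fz_\lambda$. In particular, the localizations of $M$ at points near $\lambda$ are localizations of $M_\lambda$. When identifying a localization we ignore isogenies and normal subgroups which act trivially.

\begin{lemma}\label{lem:loc}
\begin{enumerate}
\item $M_\lambda$ is admissible, and $\fa^*=\fz_\lambda\oplus\fa^*(M_\lambda)$. Moreover $N_y\git H_y=\fa^*/W_\lambda$ and $N_y\git H_y^\circ=\fa^*/W(M_\lambda)$, so that $W(M_\lambda)\subseteq W_\lambda$.
\item If $\lambda$ is a general point of an irreducible subvariety $F\subseteq\fa^*$, then $F\subseteq\lambda+\fz_\lambda$. In particular, $\rk M_\lambda\le\codim F$.
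\end{enumerate}
\end{lemma}

\begin{proof}
\textit{i)} Coisotropy is a local property, and it is not affected by induction from $G_\lambda$. The tangent spaces of $M$ at $y$ and of $M_\lambda$ at its base point differ by $\fg/\fg_\lambda$ and a trivial module. Since $\fg/\fg_\lambda$ is the sum of two mutually dual modules, $M_\lambda$ satisfies (A).

By Theorem~\ref{thm:slice}, the germ of $N_y\git H_y$ at its vertex is the germ of $\fa^*/W_\lambda$ at $\lambda$, compatibly with the maps to $\ft^*/W_{G_\lambda}$. Such a germ determines the pair in Theorem~\ref{thm:losev}. The remaining assertions follow from the product decomposition.

\textit{ii)} For $\lambda'\in F$ near $\lambda$ we have $G_{\lambda'}=G_\lambda$, and the closed orbit over $\lambda'$ has stabilizer conjugate to $H_y$. So this orbit contains an $H_y$-fixed point $(u,v)\in N_y$. Then $\mu_V(v)=0$, and \eqref{eq:model} gives
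\[
\lambda+e_y+u=\lambda'+n
\]
with $n$ nilpotent and fixed by $H_y$. A nilpotent element commuting with $\fh_y$ is orthogonal to $\fh_y$. This applies to $e_y$ and $n$. Since also $u\in\fh_y^\perp$, we get $\lambda'-\lambda\in\fz_\lambda$.
\end{proof}

\begin{lemma}\label{lem:generic}
\begin{enumerate}
\item If $\rk M=0$, then $N=0$.
\item The general fiber of $\Psi$ is a single orbit $G/L_0$, where $[L,L]\subseteq L_0\subseteq L$ and $\fa^*=\fl\cap\fl_0^\perp$.
\item If $N=N_1\oplus N_2$ as an $H$-module and $N_2\ne0$, then $\CC[N]^H\ne\CC[N_1]^H$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{i)} The module $N$ has only constant invariants. So $e=0$, since otherwise $\CC f$ is a trivial summand. Also $\fh^\perp=0$, since it carries a non-degenerate quadratic form. A symplectic module with only constant invariants is a sum of standard modules of distinct symplectic factors of the group \cite{Kn06,Kn07}. A long root $\SL(2)$ in such a factor would violate (A). Hence $V=0$.

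\textit{ii)} Apply \textit{i)} to $M_\lambda$ for general $\lambda$. It gives $N_y=\fz_\lambda=\fa^*$ and $H_y^\circ=G'$.

\textit{iii)} Otherwise a general point $(n_1,n_2)$ would lie in the same fiber as $(n_1,0)$. By \textit{ii)} they would lie in the same orbit, which is absurd.
\end{proof}

An irreducible hypersurface $F\subset\fa^*$ is a \emph{wall} if $\rk M_\lambda=1$ for general $\lambda\in F$. We then write $M_F:=M_\lambda$ and $\fg_F:=\fg_\lambda$. By Lemma~\ref{lem:loc}, the walls are finitely many hyperplanes, and they are linear by homogeneity. If $\rk M_\lambda=0$ then $G_\lambda=L$. So any hyperplane of $\fa^*$ whose centralizer is larger than $L$ is a wall.

The next proof is a purity argument of the kind used in \cite{Kn90,Lo09}.

\begin{proposition}\label{prop:refl}
The group $W$ is generated by reflections, and $W(M_\lambda)=W_\lambda$ for all $\lambda$.
\end{proposition}

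\begin{proof}
Let $R$ be the set of non-trivial elements of the groups $W(M_F)$, where $F$ runs through the walls. This is a set of reflections which is stable under conjugation. Let $W'$ be the group it generates. Let $N'$ be the normalization of $N\times_{\fa^*/W}\fa^*/W'$. It is a Galois cover of $N$ with group $W/W'$. It is irreducible because the general fibers of $N\to\fa^*/W$ are orbits of the connected group $H$.

We claim that $N'\to N$ is unramified in codimension one. By equidimensionality it suffices to look over a general point $\lambda$ of the mirror of a reflection $s\in W$. If $s\in W'$, then $\fa^*/W'\to\fa^*/W$ is \'etale there. Otherwise $W(M_\lambda)=1$. Then Lemma~\ref{lem:loc} shows that $\Psi$ lifts locally to $\fa^*$, so the cover has local sections. This proves the claim.

By purity of the branch locus, $N'$ is \'etale over the vector space $N$. Hence $W'=W$. Every reflection in $W$ is then conjugate to an element of $R$, so it lies in $R$. Finally, $W_\lambda$ is generated by reflections. Each of them lies in $W(M_{\lambda'})$ for points $\lambda'$ arbitrarily close to $\lambda$, hence in $W(M_\lambda)$.
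\end{proof}

\section{The rank-$1$-case}

Knop \cite[Table~1]{Kn06} classified the irreducible coisotropic symplectic modules. We need two parts of his list.
\begin{itemize}
\item[(K1)] The modules of rank one are those in the last block of Table~\ref{tab}, together with $\Lambda_0^3\Sp(6)$, $\SL(2)\otimes\SO(2n+1)$, $\Sp(2n)\otimes\SO(3)$ and $\SL(2)\otimes\mathsf G_2$.
\item[(K2)] The modules of rank two have Weyl group of type $\mathsf B_2$, except for $\Sp(2n)\otimes\SO(4)$ with $n\ge2$ and $\SL(2)\otimes\Spin(9)$.
\end{itemize}

\begin{table}[ht]
\caption{}\label{tab}
\renewcommand{\arraystretch}{1.15}
$\begin{array}{l|l|l}
\fg&M&\sigma\\\hline
\fsl_2&G\times(e+\CC f)\quad\text{(Whittaker type)}&\alpha\\\hline
\fsl_{n+1},\ n\ge1&T^*(G/H),\ \fh=\fgl_n&\omega_1+\omega_n\\
\fso_{2n+1},\ n\ge2&T^*(G/H),\ \fh=\fso_{2n}&\omega_1\\
\fsp_{2n},\ n\ge3&T^*(G/H),\ \fh=\fsp_2\oplus\fsp_{2n-2}&\omega_2\\
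\mathsf F_4&T^*(G/H),\ \fh=\fso_9&\omega_4\\
\mathsf G_2&T^*(G/H),\ \fh=\fsl_3&\omega_1\\
\fso_{2n},\ n\ge2&T^*(G/H),\ \fh=\fso_{2n-1}&2\eps_1\\
\fso_7&T^*(G/H),\ \fh=\mathsf G_2&2\omega_3\\\hline
\fsl_2&S^3\CC^2&\alpha\\
\fsl_6&\Lambda^3\CC^6&2\omega_3\\
\fso_{11}&\CC^{32}&2\omega_5\\
\fso_{12}&\CC^{32}&2\omega_6\\
\mathsf E_7&\CC^{56}&2\omega_7\\
\fsl_2\oplus\fso_{2n},\ n\ge2&\CC^2\otimes\CC^{2n}&\alpha+2\eps_1\\
\fsl_2\oplus\fso_7&\CC^2\otimes\CC^8&\alpha+2\omega_3
\end{array}$
\end{table}

\begin{proposition}\label{prop:rank1}
Let $\rk M=1$.
\begin{enumerate}
\item If $W=1$, then $M=U\oplus U^*$ for an irreducible $G$-module $U$. Either $\dim U=1$, or $[G,G]$ acts on $U$ as $\SL(U)$ or $\Sp(U)$.
\item If $W\ne1$, then $M$ appears in Table~\ref{tab}. The last column gives, up to $W_G$, the generator of $\fa^*$ which is primitive in the root lattice.
\end{enumerate}
\end{proposition}

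\begin{proof}
The ring $\CC[N]^H$ has a single homogeneous generator. If a submodule $N_1\subseteq N$ has a non-constant invariant, then this generator is a function on $N_1$. So $N_1=N$ by Lemma~\ref{lem:generic}.

If $e\ne0$, we get $N=\CC f$. Then $\fg=\fsl_2\oplus\fh$, and $M$ is of Whittaker type.

If $e=0$ and $H\ne G$, we get $N=\fh^\perp$. Then $M=T^*(G/H)$, where $G/H$ is affine and spherical of rank one \cite{Kn90}. The second block of the table is Akhiezer's list of these spaces \cite{Akh}; see also \cite[Tables~1 and~3]{Kn19}.

Now let $H=G$. If $V$ contains $U\oplus U^*$ with $U$ irreducible, then $V=U\oplus U^*$ and the pairing generates the invariants. So all $S^kU$ are irreducible, which is well known to leave the possibilities in \textit{i)}. The generator has weight $2$, so $W=1$.

Otherwise $V$ is a sum of pairwise non-isomorphic irreducible symplectic modules. If none of them had a non-constant invariant, they would be standard modules of distinct symplectic factors, and $\rk M=0$. So $V$ is irreducible and occurs in (K1). The four additional cases there violate (A): a long root of the first factor gives the indices $5$, $2n+1$, $3$, $7$. In the remaining cases $\fa^*$ is spanned by the highest weight $\chi$, since $\mu(v_\chi+v_{-\chi})$ is a non-zero multiple of $\chi$.

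Throughout the table the generating invariant has weight $4$, so $W=\{\pm1\}$.
\end{proof}

We return to arbitrary rank and read off the consequences for $\fq$. By Proposition~\ref{prop:refl}, a wall $F$ is a mirror if and only if $M_F$ appears in Table~\ref{tab}.

\begin{lemma}\label{lem:assoc}
Let $\sigma\in\Sigma$. There are pairwise strongly orthogonal roots $\gamma_1,\dots,\gamma_k$ of $\fq$ such that:
\begin{enumerate}
\item their coroots $\sigma_1,\dots,\sigma_k$ have sum $\sigma$;
\item the weight space of $\fa^*$ in $\fq$ with weight $\sigma^\vee$ is $\fq_{\gamma_1}\oplus\dots\oplus\fq_{\gamma_k}$.
\end{enumerate}
\end{lemma}

We call the $\gamma_i$ the roots \emph{associated} with $\sigma$.

\begin{proof}
Let $F=\ker\sigma^\vee$. Let $\fg_1,\dots,\fg_k$ be the simple factors of $\fg_F$ which are not contained in $\fl$, and let $\sigma_i$ be the components of $\sigma$. We have $\fa^*=F\oplus\CC\sigma$. So the weight space in \textit{ii)} is the sum of the eigenspaces of $\sigma_i$ in $\fq\cap\fg_i^\vee$ with eigenvalue $2$. It suffices to show that each of these is a root space of $\fq$ with coroot $\sigma_i$.

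Suppose that $\sigma_i$ is a root. By the table it is a short root of $\fg_i$, where all roots count as short if $\fg_i$ is simply laced. Then $\sigma_i^\vee$ is a long root of $\fg_i^\vee$. Its root space is the whole eigenspace of $\sigma_i$ in $\fg_i^\vee$ with eigenvalue $2$. Being one-dimensional, it commutes with $[\fl^\vee,\fl^\vee]$. This settles the case.

Otherwise $(\fg_i,\sigma_i)$ occurs in the following list. We write $S_d$ for the irreducible $\fsl_2$-module of dimension $d$. The last column describes a homomorphism $\fsl_2\oplus\fsl_2\to\fg_i^\vee$, by its standard module in the classical cases.
\[
\begin{array}{l|l|l|l}
\fg_i&\sigma_i&\fg_i^\vee&\fsl_2\oplus\fsl_2\to\fg_i^\vee\\\hline
\fso_{2n},\ n\ge3&2\eps_1&\fso_{2n}&S_3\boxtimes S_1\oplus S_1\boxtimes S_{2n-3}\\
\fso_{2n+1},\ n=3,5&2\omega_n&\fsp_{2n}&S_2\boxtimes S_n\\
\fsl_6&2\omega_3&\fsl_6&S_2\boxtimes S_3\\
\fso_{12}&2\omega_6&\fso_{12}&S_2\boxtimes S_6\\
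\mathsf E_7&2\omega_7&\mathsf E_7&\text{principal in the factors of }\mathsf A_1\times\mathsf F_4
\end{array}
\]
In each row the first factor has semisimple element $\sigma_i$, and the second factor is principal in the centralizer $\fl^\vee\cap\fg_i^\vee$ of $\sigma_i$. In the last row this holds because a principal $\fsl_2$ of $\mathsf F_4$ is principal in $\mathsf E_6$. After conjugating by $L^\vee$, the first factor therefore lies in $\fq\cap\fg_i^\vee$. The latter is reductive of rank one, since $\fl^\vee\cap\fg_i^\vee$ is a maximal Levi subalgebra. So the two coincide.
\end{proof}

Roots of $\fq$ which do not belong to a mirror put a strong restriction on $M$. Identities like \eqref{eq:index} below were used by Losev to compute Weyl groups \cite{Lo08}. We write $\equiv$ for isomorphism of $\fsl_2$-modules up to trivial summands.

\begin{lemma}\label{lem:horo}
Let $a$ be a root of $\fq$ whose kernel $F$ in $\fa^*$ is not a mirror. Then $\fq_a=\fg^\vee_{\alpha^\vee}$ for a root $\alpha$ of $G$, and the root subalgebra $\fsl_2(\alpha)$ is an ideal of $\fg_F$. Moreover, $\fh$ contains a conjugate $\fs$ of $\fsl_2(\alpha)$ such that, as $\fs$-modules,
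\begin{equation}\label{eq:index}
V\oplus\fg_f\oplus S_3\ \equiv\ 2\fh\oplus 2S_2 .
\end{equation}
\end{lemma}

\begin{proof}
The space $\fq_a$ lies in $\fg_F^\vee$ but not in $\fl^\vee$. So $F$ is a wall, and $M_F=U\oplus U^*$ with $\dim U\ge2$. Hence $\fq_a$ lies in the dual of the factor $\fsl_n$ or $\fsp_{2n}$ acting on $U$. In this dual, the principal $\fsl_2$ of $\fl^\vee$ has standard module $S_{n-1}\oplus S_1$ or $S_{2n-1}\oplus2S_1$, respectively. Its centralizer is abelian unless $\dim U=2$. This proves the first assertion.

Let $\fs$ be the factor acting on $U$. It fixes a point $y$ with $T_yM\equiv\fg/\fg_F\oplus2S_2$, and $\fg_F\equiv S_3$. After conjugation we have $y\in N$. Then $\fs\subseteq\fh$ and $T_yM\cong\fg/\fh\oplus\fg_f/\fh\oplus V$. Comparing the two expressions gives \eqref{eq:index}.
\end{proof}

\section{The rank-$2$-case}

\begin{proposition}\label{prop:rank2}
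Let $\gamma$ and $\delta$ be associated with distinct elements $\sigma$ and $\tau$ of $\Sigma$. Then $\gamma-\delta$ is not a root of $\fq$.
\end{proposition}

\begin{proof}
Assume that $a:=\gamma-\delta$ is a root. We localize at a general point of $\ker\sigma^\vee\cap\ker\tau^\vee$. By Lemma~\ref{lem:loc} and Proposition~\ref{prop:refl} we may then assume that $\rk M=2$ and $\Sigma=\{\sigma,\tau\}$. Since $W$ has no linear invariants,
\begin{equation}\label{eq:noquad}
V\text{ has no non-zero $H$-invariant quadratic form.}
\end{equation}
The restriction of $a$ to $\fa^*$ is $\sigma^\vee-\tau^\vee$. Its kernel $F$ meets the interior of the chamber, so $F$ is not a mirror. Let $\alpha$ and $\fs$ be as in Lemma~\ref{lem:horo}.

\emph{Step 1: $W$ is of type $\mathsf A_1\times\mathsf A_1$ or $\mathsf A_2$.} The roots $\gamma_i$ associated with $\sigma$ are orthogonal, and $a$ is not in their span. Therefore
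\[
2-\langle\sigma,\tau^\vee\rangle=\sum_i\langle\sigma_i,a\rangle\le\sum_i4\cos^2\angle(\gamma_i,a)<4 .
\]
So the non-positive integer $\langle\sigma,\tau^\vee\rangle$ is $0$ or $-1$. The same holds for $\langle\tau,\sigma^\vee\rangle$. This proves the claim. It also shows that $\langle\sigma,\alpha^\vee\rangle=2$ in the first case and $\langle\sigma,\alpha^\vee\rangle=3$ in the second.

\emph{Step 2: $M$ is not $T^*(G/H)$.} Otherwise $\fa^*$, $L$ and $W$ are the invariants of the affine spherical variety $G/H$ \cite{Kn90}. Since all chambers are conjugate, we may assume that $\sigma$ and $\tau$ are its spherical roots.

Knop and Schalke attach to $\sigma$ and $\tau$ disjoint sets $\sigma^\wedge$ and $\tau^\wedge$ of coroots of $G$, whose union is a basis of an additively closed subsystem. Moreover, $\sigma$ is the semisimple element of an $\fsl_2$-triple in $\fq$ whose nilpotent elements have weights $\pm\sigma^\vee$ and lie in the sums of the root spaces of $\pm\sigma^\wedge$. The same holds for $\tau$. For all this see \cite[Thms.~7.3, 7.7 and Prop.~9.10]{KS} and \cite[\S2]{Kn19}.

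The components of these nilpotent elements in the factors $\fg_i^\vee$ span the spaces $\fq_{\pm\gamma_i}$. So $\fq_\gamma$ is supported on $\sigma^\wedge$, and likewise $\fq_{-\delta}$ on $-\tau^\wedge$. Hence $[\fq_\gamma,\fq_{-\delta}]=0$, which is impossible if $a$ is a root.

\emph{Step 3: $M$ is not an irreducible $G$-module.} By Step~1 and (K2) there are two cases.

For $\Sp(2n)\otimes\SO(4)$ we have $\fa^*=\{(x,y,0,\dots,0;x,y)\}$, and we may take $\sigma^\vee=x+y$ and $\tau^\vee=x-y$. The coroots of $G$ restrict to $0$, $\pm x$, $\pm y$ and $\pm x\pm y$. None of these equals $\sigma^\vee-\tau^\vee=2y$.

For $\SL(2)\otimes\Spin(9)$, equation \eqref{eq:index} says that the $\fs$-index of $V$ is that of $\fg$ minus $2$. If $\fs$ is the first factor, these numbers are $16$ and $2$. For a long root of $\fso_9$ they are $8$ and $12$, and for a short root they are $16$ and $26$.

\emph{Step 4: One of the two mirrors is of Whittaker type.} There is a decomposition $N=N_1\oplus N_2$ into graded $H$-modules such that $N_1$ has a non-constant invariant and $N_2\ne0$:
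\begin{itemize}
\item If $e\ne0$, take $N_1=\CC f$ and use $\rk M=2$.
\item If $e=0$ and $H\ne G$, take $N_1=\fh^\perp$ and use Step~2.
\item If $H=G$, then by \eqref{eq:noquad} the module $V$ is a sum of pairwise non-isomorphic irreducible symplectic modules. As in Proposition~\ref{prop:rank1}, one of them has a non-constant invariant. Take it for $N_1$ and use Step~3.
\end{itemize}
Let $\Gm^2$ act by scaling $N_1$ and $N_2$. The ring $\CC[N]^H=\CC[\fa^*]^W$ is freely generated by two eigenvectors $I_1,I_2$ of this torus. Their weights are linearly independent by Lemma~\ref{lem:generic}\,\textit{iii)}. So $\{I_1I_2\ne0\}\subseteq\fa^*/W$ is a single $\Gm^2$-orbit, and every closed $G$-orbit over it has stabilizer conjugate to $L_0$.

By Proposition~\ref{prop:rank1}, the stabilizer is larger than $L_0$ over every wall which is not of Whittaker type. The image of such a wall in $\fa^*/W$ is therefore one of the two coordinate axes. In type $\mathsf A_2$ the image of the mirrors is a cuspidal curve, so they are of Whittaker type. In type $\mathsf A_1\times\mathsf A_1$ the two mirrors and $F$ have three distinct images, so one of the mirrors is of Whittaker type.

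By symmetry we may assume that $\ker\sigma^\vee$ is of Whittaker type. Then $\sigma$ is a root of $G$, and $\fsl_2(\sigma)$ is an ideal in the centralizer of $\ker\sigma^\vee$. Since $\sigma\ne\alpha$ and $\langle\sigma,\alpha^\vee\rangle\in\{2,3\}$, both roots belong to one simple factor $\fg_0$ of $\fg$, with $\sigma$ long and $\alpha$ short.

\emph{Step 5: $\fg_0$ is $\mathsf G_2$ or $\fso_5$.} If $\fg_0\ne\mathsf G_2$, then $W$ is of type $\mathsf A_1\times\mathsf A_1$. So $\ker\tau^\vee=\CC\sigma$ and $\ker\sigma^\vee=\CC\tau$. The root $\beta:=s_\alpha\sigma$ is long, and $\beta^\vee=\sigma^\vee-\alpha^\vee$. Hence $\fq_\delta=[\fq_\gamma,\fq_{-a}]=\fg^\vee_{\beta^\vee}$. This means that $\beta$ is the component of $\tau$ in a simple factor of the centralizer of $\sigma$. By Table~\ref{tab}, $\beta$ is short in that factor, so the factor is simply laced.

The centralizer of a long root has type $\mathsf C_{n-1}$ in $\mathsf C_n$ and type $\mathsf C_3$ in $\mathsf F_4$. This leaves $\fg_0=\fso_{2n+1}$ with $n\ge2$. We may take
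\[
\sigma=\eps_1+\eps_2,\qquad\alpha=\eps_2,\qquad\beta=\eps_1-\eps_2 .
\]
Suppose $n\ge3$. Applying the table to the factor $\fso_{2n-3}$ of the centralizer of $\sigma$, we see that the coefficient $c$ of $\eps_3$ in $\tau$ is $0$ or $\pm1$. If $c=0$, then $\eps_2$ and $\eps_3$ are both roots of $\fg_F$, so $\fsl_2(\alpha)$ is not an ideal of $\fg_F$. If $c=\pm1$, then $\eps_1-c\eps_3$ is a root of the centralizer of $\tau$, so $\fsl_2(\sigma)$ is not an ideal there. Both are impossible. Hence $n=2$.

\emph{Step 6: The two remaining cases.} Put $\fh_0:=\fh\cap\fg_0$. This is an ideal of $\fh$ containing $\fs$, hence reductive, and $\fh\equiv\fh_0$. The component $f_0$ of $f$ in $\fg_0$ commutes with $\fs$.

Let $\fg_0=\mathsf G_2$. Then $\fg_0\equiv S_3\oplus2S_4$, and the centralizer of $\fs$ in $\fg_0$ is a long root $\fsl_2$. If $f_0\ne0$, then $\fh_0=\fs$ while $\fg_f$ contains $S_4$. This contradicts \eqref{eq:index}. If $f_0=0$, then \eqref{eq:index} forces $\fh_0$ to contain $S_4$. As $\fh_0$ is an orthogonal module, it contains both copies, so $\fh_0=\fg_0$. Now $V\equiv2S_4\oplus2S_2$ has index $22$. But the index of a $\mathsf G_2$-module with respect to a short root is divisible by $3$.

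Let $\fg_0=\fso_5$. Then $\fg_0\equiv3S_3$, and the centralizer of $\fs$ in $\fg_0$ is $\fso_2$. So $f_0=0$, and \eqref{eq:index} reads
\[
V\oplus4S_3\equiv2\fh_0\oplus2S_2 .
\]
Hence $\dim\fh_0\ge6$, and $\fh_0$ is $\fso_5$ or $\fso_4$.

If $\fh_0=\fso_5$, then $V\equiv2S_3\oplus2S_2$ has index $10$. Its index with respect to a long root is then $5$, which violates (A).

If $\fh_0=\fso_4=\fsl_2\oplus\fsl_2$, then $\fs$ is the diagonal and $V\equiv2S_2$. So the non-trivial part of the $\fh_0$-module $V$ consists of two standard modules. If they belong to different factors, then each factor has index $5$ on $\fg/\fh\oplus N$, again violating (A). If they belong to the same factor, they form an $H$-submodule $\CC^2\otimes E$, where $E$ is a two-dimensional orthogonal space. The connected group $H$ acts on it through $\SL(2)\times\SO(E)$. So the determinant is an invariant quadratic form, contradicting \eqref{eq:noquad}.
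\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textit{i)} By Lemma~\ref{lem:assoc}, each $\sigma^\vee$ is the restriction of a coroot of $G$. So it is integral on $\tilde\Xi$. Since $\Sigma$ is a set of simple roots for the finite reflection group $W$, we obtain a based root datum.

\textit{ii)} For $\sigma\in\Sigma$ choose $\fsl_2$-triples $(e_i,\sigma_i,f_i)$ in $\fq$ for its associated roots. Put $e_\sigma=\sum e_i$ and $f_\sigma=\sum f_i$. For $x\in\fa^*$ and $\tau\ne\sigma$, Lemma~\ref{lem:assoc} and Proposition~\ref{prop:rank2} give
\[
[x,e_\sigma]=\langle x,\sigma^\vee\rangle e_\sigma,\quad
[x,f_\sigma]=-\langle x,\sigma^\vee\rangle f_\sigma,\quad
[e_\sigma,f_\sigma]=\sigma,\quad[e_\sigma,f_\tau]=0 .
\]
Thus $f_\tau$ is a highest weight vector of weight $-\langle\sigma,\tau^\vee\rangle$ for the triple $(e_\sigma,\sigma,f_\sigma)$, and $e_\tau$ is a lowest weight vector of the opposite weight. Since $\fq$ is finite-dimensional, the Serre relations follow.

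We get a homomorphism $\fg_M^\vee\to\fq$ which is the identity on $\fa^*$, hence injective. It integrates to $G_M^\vee$ because it does so on the maximal torus.

\textit{iii)} Any other extension maps $e_\sigma$ to $\sum c_ie_i$ and $f_\sigma$ to $\sum c_i^{-1}f_i$ with $c_i\ne0$. The roots associated with the various elements of $\Sigma$ lie in an open half-space, and no difference of two of them is a root. So they are linearly independent. Hence the scalars $c_i$, for all $\sigma$ at once, are realized by one element of the connected center of $L^\vee$.

\textit{iv)} If $L_0$ is connected, then $\Xi=\Lambda\cap\fa^*$. So $\tilde\Xi=\Xi$ and $\varphi$ is injective on the maximal torus, which contains its kernel.
\end{proof}

\section{Recovering the variety}\label{sec:recover}

A wall $F$ is \emph{special} if $M_F$ is $T^*\CC$ with an action of a torus, or $T^*(\SL(2)/\Gm)$. Theorem~\ref{thm:B} is the following statement.

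\begin{theorem}\label{thm:unique}
Let $M$ and $M'$ be admissible with connected generic stabilizers. Assume that they have the same $\fa^*$, the same $W$ and the same special walls. Then $M\cong M'$ as Hamiltonian $G$-varieties.
\end{theorem}

Both varieties have the same generic stabilizer $L_0$, since it is determined by its Lie algebra. They also have the same walls, because a wall with $\fg_F=\fl$ is special. Put $C:=\fa^*/W$. We first find local isomorphisms and then glue them, following the pattern of Knop's proof of Delzant's conjecture \cite{Kn11}.

\begin{lemma}\label{lem:lociso}
Let $\lambda$ be a general point of a wall $F$. Then $M$ and $M'$ are isomorphic, as Hamiltonian $G$-manifolds over $C$, above an analytic neighborhood of the image of $\lambda$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:refl} we have $N_y\git H_y=N_y\git H_y^\circ$. The general fiber of this quotient is a single $H_y^\circ$-orbit. So $H_y$ is the product of $H_y^\circ$ and a conjugate of $L_0$. Hence $H_y$ is connected. We show that $(H_y,e_y,V_y)$ is determined up to $G_\lambda$-conjugacy. The group $G'$ is known, since its Lie algebra is $\fg_F\cap F^\perp$.

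If $F$ is not a mirror, then $H_y=G'$, $e_y=0$ and $V_y=U\oplus U^*$. The module $U$ has an extreme weight which is a character of $L\cap G'$ with kernel $L_0$. This determines the weight up to sign, and hence $V_y$.

If $F$ is a mirror, then $\fg_F$ and the line $\fa^*\cap F^\perp$ determine the entry of Table~\ref{tab} up to inner automorphisms. The only exceptions are the three entries for $\fsl_2$. The entry $S^3\CC^2$ does not occur, since its generic stabilizer has order $3$. The other two are distinguished by whether $F$ is special.

Theorem~\ref{thm:slice} now gives a local isomorphism. It induces an automorphism of the germ of $\fa^*/W_\lambda$ over $\ft^*/W_{G_\lambda}$. This automorphism comes from an element of $W_{G_\lambda}$ which acts by $\pm1$ on $\fa^*\cap F^\perp$. It can be non-trivial only if $F$ is not a mirror and $U\cong U^*$. In that case $V_y=U\otimes\CC^2$, and composing with a reflection in $\mathrm O(2)$ makes it trivial.
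\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Let $\fa_0^*\subseteq\fa^*$ be the open set where the localizations of $M$ and $M'$ have rank zero. Its complement is the union of the walls and a set of codimension at least two. Over $\lambda\in\fa_0^*$ both fibers are $G/L_0$, with moment map $gL_0\mapsto g\lambda$. The $G$-isomorphisms between them which respect the moment maps form a torsor under $A:=L/L_0$.

In this way we obtain a $W$-equivariant algebraic $A$-torsor over $\fa_0^*$. It has sections, since $\fa_0^*$ has trivial Picard group. A section is an isomorphism over $\fa_0^*$ between $\tilde M:=M\times_C\fa^*$ and $\tilde M':=M'\times_C\fa^*$.

\emph{Orders along the walls.} Let $p$ be a section and let $\iota$ be a local isomorphism near a general point of a wall $F$. Then $p=\iota\circ a$, where $a$ is a holomorphic $A$-valued function defined off $F$. For each $\nu\in\Xi$ there is a non-zero regular function $r_\nu$ on $\tilde M$ which has weight $\nu$ for the action of $A$ over $\fa_0^*$. The formula $\nu(a)=(r_\nu\circ\iota^{-1}p)/r_\nu$ shows that $a$ is meromorphic. So it has an order along $F$, which is a cocharacter of $A$.

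This order does not depend on $\iota$. Indeed, if $a$ itself extends to an automorphism across $F$, then $\nu(a)^nr_\nu$ is holomorphic for all $n\in\ZZ$, so $\nu(a)$ is a unit. The order is therefore constant along $F$.

Multiplying $p$ by cocharacters evaluated on the equations of the walls, we can make all orders zero. The set $P$ of sections with this property is a torsor under the constant group $A$. Both $W$ and the grading group $\Gm$ act on $P$.

\emph{An invariant section.} For each simple reflection $s$ fix a general point $\lambda_s$ of its mirror and a local isomorphism $\iota_s$. Write $p=\iota_s\circ a_s$ for $p\in P$. Since $\Sigma$ is linearly independent, the map $A\to\prod_sA/(A^s)^\circ$ is surjective. So we can choose $p\in P$ with $a_s(\lambda_s)\in(A^s)^\circ$ for all $s$.

The section $\iota_s$ is $s$-invariant. Hence the constant by which $sp$ and $p$ differ is $s(a_s(\lambda_s))\,a_s(\lambda_s)^{-1}=1$. So $p$ is $W$-invariant. It descends to a birational $G$-map $p:M\dashrightarrow M'$ which respects the moment maps.

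\emph{Extension across the walls.} Let $\lambda$ be one of the $\lambda_s$, or a general point of a wall which is not a mirror. Near $\lambda$ write $p=\iota\circ a$. By our choice of $p$ we have $a=\exp\xi$, where $\xi$ is a holomorphic $W_\lambda$-equivariant map to the Lie algebra of $A$. We view $\xi$ as an invariant $1$-form on $\fa^*$. Then $\xi=\sum g_j\,dI_j$, where the $I_j$ are coordinates on $\fa^*/W_\lambda$ and the $g_j$ are holomorphic functions of them.

On the model in Theorem~\ref{thm:slice} we take the following coordinates $I_j$. First we take the linear forms on $\fz_\lambda$. The last coordinate is the Casimir function of $G'$ for a mirror, and the pairing on $U\oplus U^*$ otherwise.

All these functions have complete Hamiltonian flows. For an invariant polynomial $I$ in the moment map, the flow is $m\mapsto\exp(t\,dI_{\mu(m)})m$. For the pairing, it is the action of the scalars on $U$. The flows commute and preserve the fibers of $\Psi$. Flowing along each $I_j$ for time $g_j$ therefore defines an automorphism which extends $a$ across the wall.

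Every mirror is conjugate to a simple one, and $\Psi$ is equidimensional. So $p$ and $p^{-1}$ are regular in codimension one. As $M$ and $M'$ are smooth and affine, $p$ is an isomorphism.

\emph{The symplectic forms.} In the local description above, $p^*\omega'-\omega$ is the pull-back of $\pm d\xi$. The same description is valid near points of $\fa_0^*$. So this difference comes from a $2$-form $\eta$ on $\fa^*$ which is holomorphic outside codimension two, hence everywhere.

The grading group changes $p$ only by constant elements of $A$, and these preserve $\omega$. So $\eta$ has weight $2$. A non-zero homogeneous $2$-form on $\fa^*$ has weight at least $4$. Hence $\eta=0$.
\end{proof}

\end{document}
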